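\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{int}

\title{Infinitely generated contact mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct closed tight contact 3-manifolds whose contact mapping class groups are not finitely generated. More generally, a countable wedge of copies of any finite connected complex is a homotopy retract of a component of the space of contact structures on some closed irreducible 3-manifold. We also find an exceptional Legendrian link whose space of Legendrian embeddings has infinitely generated fundamental group.
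\end{abstract}

\maketitle

\section{Introduction}

Two Legendrian links in a contact 3-manifold are \textit{coarsely equivalent} if a contactomorphism carries one to the other. Exceptional links, that is, links with tight complement in an overtwisted manifold, have been classified in this sense for Hopf links \cite{GO}, torus knots \cite{EMM} and the connected sum of two Hopf links \cite{LO}. To pass from a coarse classification to one up to Legendrian isotopy, one needs the \textit{contact mapping class group}, the group of contactomorphisms modulo contact isotopy. It is understood for only a few manifolds, among them the 3-sphere \cite{E2}, \cite{V}, $S^1\times S^2$ \cite{DG}, lens spaces \cite{Mi} and Legendrian circle bundles \cite{GM}. Essential loops of contact structures appear in \cite{GG} and \cite{Bo}, and smoothly trivial contact mapping classes of infinite order in \cite{FM}.

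In this paper, we study how large this group can be. One might expect it to be finitely generated. The smooth mapping class group of a closed oriented 3-manifold is finitely presented, by \cite{HM} and geometrization, and tight contact structures obey strong finiteness theorems \cite{CGH}. Infinite generation does occur for symplectic Torelli groups of K3 surfaces \cite{SS}, but we know of no earlier example for contact 3-manifolds.

Denote by $\Cont(M,\xi)$ the group of co-orientation preserving contactomorphisms, and by $\cC(M,\xi)$ the space of contact structures isotopic to $\xi$. For a connected complex $K$, let $K_\infty$ be the wedge of countably many copies of $K$.

\begin{theorem}\label{thm:infinite}
There is a closed, irreducible, tight contact 3-manifold $(M,\xi)$ such that $\pi_k\Cont(M,\xi)$ is not finitely generated for any $k\geq0$. In particular, its contact mapping class group is not finitely generated.
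\end{theorem}

This is a special case of a universality theorem.

\begin{theorem}\label{thm:universal}
For every finite connected CW complex $K$ there is a closed, irreducible, tight contact 3-manifold $(M,\xi)$ with the following properties.
\begin{enumerate}
\item $K_\infty$ is a homotopy retract of $\cC(M,\xi)$.
\item A finite index subgroup of $\pi_0\Cont(M,\xi)$ retracts onto a subgroup isomorphic to $\pi_1K_\infty$, all of whose elements are smoothly isotopic to the identity.
\end{enumerate}
\end{theorem}

Taking for $\pi_1K$ Higman's universal finitely presented group \cite{Hi}, we have:

\begin{corollary}
There is a closed tight contact 3-manifold whose contact mapping class group contains every finitely presented group.
\end{corollary}

The same phenomenon occurs for exceptional links.

\begin{theorem}\label{thm:link}
There is an exceptional Legendrian link $L$ in a closed overtwisted contact 3-manifold such that the fundamental group of the space of Legendrian embeddings, based at $L$, is not finitely generated.
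\end{theorem}

\begin{remark}
We glue thickened tori and balls along discs, so that bypasses travel between the pieces under prescribed constraints. The slopes of the tori then define a map from $\cC(M,\xi)$ to a finite complex. One loop in this complex changes the Giroux torsion of a further thickened torus, so the map lifts to an infinite cyclic cover. The analysis of the discs is the state traversal method of Colin \cite{C1} and Honda \cite{H2}. The use of covering spaces in gluing goes back to \cite{C2} and \cite{HKM}, and tori were used to detect loops of contact structures in \cite{GG}. The constraints are modelled on the constraint logic of Hearn and Demaine \cite{HD}.
\end{remark}

\begin{remark}
Our manifolds contain non-separating incompressible tori, and our contact structures can be given Giroux torsion. The method says nothing about hyperbolic or strongly fillable contact manifolds, or about links in $S^3$.
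\end{remark}

The paper is organized as follows. Section~\ref{sec:tight} builds a tight manifold $C$ with boundary and bounds the slopes of its tori. Section~\ref{sec:closed} embeds $C$ in a closed manifold without weakening these bounds; see Remark~\ref{rem:wand} for its relation to the literature. Section~\ref{sec:families} realizes the required families of contact structures, and Section~\ref{sec:proofs} proves the theorems. Two explicit computations are postponed to Section~\ref{sec:computations}.

\section{Tight contact structures on unions of thickened tori and balls}\label{sec:tight}

All contact structures are positive and co-oriented. We use convex surfaces, bypasses and basic slices as in \cite{G1} and \cite{H1}.

\subsection{Isotopies of discs.}
A \textit{disc system} in a contact 3-manifold $Z$ is a locally finite union $\cD$ of disjoint, properly embedded, convex discs with Legendrian boundary. A \textit{bypass move} pushes one of the discs across a bypass. It takes a bypass layer from one side of the disc and attaches it to the other. An attachment is \textit{trivial} if the layer is contactomorphic to an invariant one. We use two standard facts, for which see \cite{H2}.

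\begin{itemize}
\item[(F1)] On a convex disc without closed dividing curves, a bypass attachment is trivial, or creates a closed dividing curve, or has an attaching arc that meets three distinct dividing arcs. On a sphere with connected dividing set, it is trivial or disconnects the dividing set.
\item[(F2)] If attaching a bypass to $\partial X$ along an arc gives a tight manifold, then $X$ contains no bypass along that arc. Indeed, two such bypasses would form an overtwisted disc.
\end{itemize}

The next lemma is isotopy discretization, as in the proof of the gluing theorem of \cite{H2}.

\begin{lemma}[\cite{C1}, \cite{H2}]\label{lem:discrete}
Let $S,S'\subset\Int Z$ be compact, with $S\cap\cD=\emptyset$. Suppose that a smooth isotopy with compact support in $\Int Z\setminus S$ moves $\cD$ off $S'$. Then there is a finite sequence of bypass moves and isotopies through convex surfaces, all disjoint from $S$, which either moves $\cD$ off $S'$ or ends at a disc system with overtwisted complement.
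\end{lemma}

The smooth isotopy exists in two situations. In the first, $S$ is empty and $S'$ is an overtwisted disc, which can be shrunk. In the second, $Z$ is irreducible and $S\sqcup S'$ is a disjoint union of incompressible thickened tori. There one uses the innermost disc argument, noting that no ball contains a component of $S$.

All isotopies are supported in the interior. So the lemma also applies to the interior of a convex disc whose boundary has been removed from $Z$, and to lifts of such discs to covering spaces.

Call a disc \textit{sharp} if its boundary satisfies $tb+|rot|=-1$. The following is essentially Colin's gluing lemma \cite{C1}, \cite{C2}.

\begin{lemma}\label{lem:sharp}
Suppose that $\cD$ consists of sharp discs and $Z\setminus\cD$ is tight. Then $Z$ is tight. Moreover, under the hypothesis of Lemma~\ref{lem:discrete}, a contact isotopy supported away from $S$ moves $S'$ off $\cD$.
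\end{lemma}

\begin{proof}
A disc of $\cD$ has $k=-tb$ dividing arcs and $k+1$ complementary regions. The number of positive regions minus the number of negative ones is $\pm(k-1)$, so one sign occurs only once. An attaching arc meeting three distinct dividing arcs would be adjacent to two regions of each sign. Hence every bypass move is trivial.

By Giroux flexibility, a trivial move or an isotopy through convex surfaces is realized by a contact isotopy, up to a $C^0$-small change of the discs. In particular the complement stays tight. Both claims now follow from Lemma~\ref{lem:discrete}.
\end{proof}

\subsection{Switches.}
A \textit{switch} is a disc $P$ with Legendrian boundary in a convex surface, whose dividing set consists of three parallel arcs. The region $R_+$ meets $\partial P$ in three intervals. Inside $P$ it consists of a band joining two of them and a half-disc at the third. Attaching a bypass along the arc that crosses the three dividing arcs permutes the three possible pictures cyclically.

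We name the intervals \textit{tail}, \textit{right head} and \textit{left head}, in such a way that the attachment takes each of the following states to the next:
\begin{itemize}
\item state $0$: the band joins the tail to the right head;
\item state $1$: the band joins the tail to the left head;
\item state $2$: the band joins the two heads.
\end{itemize}
We view every surface from the side which makes the words left and right correct. The bypass layer leading from state $0$ to state $1$ is called a \textit{token}. We fix a model for it, namely a ball swept out by discs $D_t$, $0\leq t\leq1$, which agree near their boundary.

To specify a dividing set, we draw disjoint switches and join their tails and heads by disjoint trees. For given states, $R_+$ is a neighborhood of the trees, bands and half-discs.

A switch can be replaced by a \textit{compound switch} with $m$ members. Inside $P$ draw a row of $m$ switches. Join the tail of $P$ to the tail of the first member, and the left head of each member to the tail of the next. Join the last left head to the left head of $P$, and all right heads to the right head of $P$.

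Let the members be in states $0$ or $1$. Then $R_+\cap P$ is a neighborhood of two trees, one containing each head of $P$. The tail of $P$ belongs to the left tree exactly when all members are in state $1$. So $P$ is in state $1$ if all its members are, and in state $0$ otherwise. By (F1), attaching a token at a member is trivial unless it changes the state of $P$, and in that case it amounts to attaching a token at $P$.

\subsection{The pieces.}
We use pieces of three kinds.

(1) \textit{Balls.} Arrange at least two switches in a ring on $S^2$, joining the right head of each to the tail of the next. Join all left heads to one point outside the ring. If some switch is in state $1$, then $R_+$ is a neighborhood of a tree and the dividing set is connected. If all are in state $0$, it is disconnected.

(2) \textit{Indicators.} Take an invariant $T^2\times I$ with two dividing curves of slope $s_0$. On its upper boundary take a switch in state $0$ whose token changes the slope to $s_1$. Attaching this token gives a basic slice. A basic slice is a bypass layer from either side, so its lower boundary carries a switch in state $1$ whose token lies in the slice. Removing that token changes the lower slope to $s_1$. An indicator is a thickened torus with these two switches. Its upper slope is $s_1$ when the upper switch is in state $1$, and its lower slope is $s_1$ when the lower switch is in state $0$. Otherwise these slopes are $s_0$.

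(3) \textit{The counter.} On $T^2=\R^2/\Z^2$ consider the oriented curves
$$\gamma_0=\{y=0\},\qquad\gamma_1=\{x+y=\tfrac12\},\qquad\gamma_2=\{x=0\},$$
with directions $(1,0)$, $(-1,1)$ and $(0,-1)$. Indices are taken modulo $3$. Let $p_i$ be the point $\gamma_{i-1}\cap\gamma_i$. At $p_i$, merge the two incoming edges into the tail of a switch $P_i$. Its right head continues along $\gamma_{i-1}$ to $p_{i-1}$, and its left head continues along $\gamma_i$ to $p_{i+1}$. The counter is a thickened torus with this picture on its upper boundary and no switch on its lower boundary.

The \textit{state of the counter} is the set $e\subset\Z/3$ of those $i$ for which $P_i$ is in state $1$. If $e$ is empty or $e=\Z/3$, then the cycle of $R_+$ is a contractible triangle, so there is a contractible dividing curve. Otherwise there is a unique $i\in e$ with $i+1\notin e$, and $R_+$ is an annulus with core $\gamma_i$. These six states, ordered by inclusion, form a hexagon $H$. Its universal cover $\widetilde H$ is a line with vertices $\{n\}$ and $\{n,n+1\}$, $n\in\Z$. The \textit{index} of a vertex of $\widetilde H$ is its largest element.

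\begin{lemma}\label{lem:stack}
\begin{enumerate}
\item Attaching a token at $P_i$ in the state $\{i+1\}$ is trivial.
\item Attaching a token at $P_{i+1}$ in the state $\{i\}$ adds a basic slice $B_i$, with boundary slopes $\gamma_i$ and $\gamma_{i+1}$.
\item Every stack $B_{[m,n]}=B_m\cup B_{m+1}\cup\dots\cup B_n$ is tight. If $B_{[m,N]}$ embeds in $B_{[0,N]}$, then $m\geq-9$.
\end{enumerate}
\end{lemma}

This is proved in Section~\ref{sec:computations}. Consecutive slices are glued by a map isotopic to the identity which matches the signed dividing sets. Such maps form a connected space, so the choice does not matter.

\subsection{The manifold $C$.}
We may assume that $K$ is a simplicial complex. Choose a vertex $v_0$, and let $\cK$ be the union of $K$ with the boundary of a triangle $v_0v_1v_2$, where $v_1,v_2$ are new vertices. Let $V$ be the vertex set of $\cK$. Define $c\colon V\to\Z/3$ by $c(v_1)=1$, $c(v_2)=2$ and $c=0$ on $K$. This is a simplicial map to the boundary of a triangle. Let $u\colon\pi_1\cK\to\Z$ be its winding number.

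Take one counter $W$, an indicator $W_v$ for each $v\in V$, and the following balls.
\begin{itemize}
\item[(a)] For each minimal subset $J\subset V$ which is not a simplex, a ball with one switch for each $v\in J$. That switch is paired with the upper switch of $W_v$.
\item[(b)] For each $v\in V$, \textit{two} balls with two switches each. In both, one switch is paired with the upper switch of $W_v$ and the other with $P_{c(v)}$.
\item[(c)] One ball with a switch for each $v\in V$, paired with the lower switch of $W_v$.
\end{itemize}
Here the upper switches of the indicators and the $P_i$ are compound, with one member for each pairing.

Glue paired switches to each other, one in state $0$ and the other in state $1$. This is the inverse of cutting along convex discs and rounding edges. The result is a compact, connected, irreducible manifold $C$ with convex boundary, containing a disc system $\cD$. A bypass move across the three dividing arcs of a disc removes a token on one side and attaches it on the other. The group $\pi_1C$ is the free product of a free group, $\pi_1W$ and the groups $\pi_1W_v$.

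A \textit{configuration} consists of states $0$ or $1$ for the paired switches, opposite in each pair, and contact structures on the pieces with the corresponding dividing sets. It is \textit{admissible} if the following hold.
\begin{itemize}
\item Every ball is tight.
\item Every indicator becomes a basic slice when tokens are attached at all of its paired switches that are in state $0$.
\item The state of the counter lies in $H$ and is given a lift $\tilde e\in\widetilde H$, of index $n$ say, such that $W\cup B_{[n,N]}\cong B_{[0,N]}$ for all large $N$.
\end{itemize}
All pieces of an admissible configuration are tight, and $n\geq-9$ by Lemma~\ref{lem:stack}(3).

Let $\sigma\subset V$ be the set of indicators with upper slope $s_1$, and $\tau\subset V$ the set with lower slope $s_1$.

\begin{lemma}\label{lem:constraints}
In an admissible configuration, $\emptyset\neq\tau\subset\sigma$ and $\sigma$ is a simplex of $\cK$. If $v\in\sigma$, then at least two members of $P_{c(v)}$ are in state $0$.
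\end{lemma}

\begin{proof}
A tight ball has a switch in state $1$, and the switch paired with it is in state $0$. For the ball (c) this gives $\tau\neq\emptyset$. For the balls (a) it shows that $\sigma$ contains no $J$. For the balls (b) it gives the last assertion. Finally, an indicator lies in a basic slice, where the slopes of nested convex tori move monotonically from $s_0$ to $s_1$. Hence $\tau\subset\sigma$.
\end{proof}

\begin{lemma}\label{lem:moves}
A bypass move on $\cD$ takes an admissible configuration to an admissible one. It leaves $\tilde e$ fixed or moves it along an edge of $\widetilde H$.
\end{lemma}

\begin{proof}
By (F1), we only need to consider a move along the arc that crosses the three dividing arcs of a disc.

We first check that attaching a token at any paired switch in state $0$ preserves the condition on that piece. For a ball, the dividing set stays connected, so the attachment is trivial. For an indicator, this is the definition. For the counter, Lemma~\ref{lem:constraints} shows that some $P_j$ has two members in state $0$. So the new state is not $\Z/3$, and it lies in $H$. By Lemma~\ref{lem:stack}, either the attachment is trivial and the index is unchanged, or it adds $B_n$ and the index becomes $n+1$. The condition is preserved in both cases.

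By (F2), no piece contains a bypass at a switch in state $0$. So the move removes a token at a switch in state $1$ and attaches it at the paired switch. We have just dealt with the receiving piece.

The other piece is a subset of what it was, so it is tight. This suffices for a ball. For an indicator, the result of attaching all missing tokens has not changed. For the counter, Giroux's criterion shows that the new state is not empty, so it lies in $H$. The condition then follows from Lemma~\ref{lem:stack}, read backwards.
\end{proof}

We give $C$ the contact structure of the following admissible \textit{initial configuration}. The indicator $W_{v_0}$ is the basic slice with its lower token removed. Every other indicator is the basic slice with all its upper tokens removed. All members of $P_0$ are in state $0$, and all members of $P_1,P_2$ are in state $1$. The counter is $B_{[0,1]}$, with $\tilde e=\{1,2\}$. Each ball then has a switch in state $1$, and we give it the tight contact structure.

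\begin{lemma}\label{lem:Ctight}
The contact manifold $C$ is tight.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:discrete} would lead, by bypass moves, to a configuration with an overtwisted piece. This contradicts Lemma~\ref{lem:moves}.
\end{proof}

\subsection{Slopes of tori.}
A subgroup $A$ is \textit{malnormal} if $gAg^{-1}\cap A=1$ for all $g\notin A$. Let $Z\supset\Int C$ be a contact manifold in whose fundamental group $\pi_1C$ embeds malnormally. Then the groups $\pi_1W_v$ are malnormal and pairwise non-conjugate.

A \textit{torus system} in $Z$ is a disjoint union $S=\bigsqcup_{v\in V}S_v$ of incompressible thickened tori, with $\pi_1S_v$ conjugate to $\pi_1W_v$. By malnormality, slopes on $S_v$ are canonically identified with slopes on $W_v$. Put
$$h(S)=\{v\in V:\Int S_v\text{ contains an incompressible convex torus of slope }s_1\}.$$

\begin{lemma}\label{lem:slopes}
\begin{enumerate}
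\item For every torus system $S\subset\Int C$, the set $h(S)$ is a non-empty simplex of $\cK$. The slope of every incompressible convex torus in $S_v$ lies in the interval $[s_0,s_1]$ swept out by the basic slice.
\item Let $S^0,\dots,S^m\subset\Int C$ be torus systems with $S^0\cap\cD=\emptyset$ and $S^i\cap S^{i+1}=\emptyset$. Let $w_i\in h(S^i)$. Choose integers $j_i\equiv c(w_i)\pmod 3$ with $j_0=0$ and $|j_{i+1}-j_i|\leq1$. Then $j_m\geq-11$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemmas~\ref{lem:discrete} and~\ref{lem:moves}, there is an admissible configuration whose discs miss $S$. The free product decomposition of $\pi_1C$ shows that $S_v$ lies in the piece $W_v$. The slopes in this piece lie between its two boundary slopes. Hence $\tau\subset h(S)\subset\sigma$, and Lemma~\ref{lem:constraints} applies.

(2) For $i=0,1,\dots,m-1$ in turn, move the discs off $S^{i+1}$ in the complement of $S^i$. We obtain a path of admissible configurations. During the $i$-th stage the discs miss $S^i$, so $w_i\in\sigma$. By Lemma~\ref{lem:constraints}, the state of the counter does not contain $c(w_i)$ during this stage.

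For $j\in\Z$, let $A_j\subset\widetilde H$ be the segment with vertices $\{j+1\}$, $\{j+1,j+2\}$ and $\{j+2\}$. The states which do not contain $j$ modulo $3$ lift to the disjoint union of the segments $A_{j+3k}$. The segments $A_j$ and $A_{j'}$ meet only if $|j-j'|\leq1$. We start in $A_0$, so by induction $\tilde e\in A_{j_i}$ during the $i$-th stage, and $\tilde e\in A_{j_m}$ at the end. The index is always at least $-9$, so $j_m+2\geq-9$.
\end{proof}

\section{Methods of construction of closed tight contact 3-manifolds}\label{sec:closed}

In this section, $C$ is any compact, connected, irreducible, tight contact 3-manifold with non-empty convex boundary.

Let $Z\supset C$. A \textit{chain} in $Z$ is a sequence $S^0,\dots,S^m$ of finite disjoint unions of incompressible thickened tori, each homotopic into $C$, with $S^i\cap S^{i+1}=\emptyset$ and $S^0\subset\Int C$. We allow $S^0$ to be empty. To \textit{transplant} the chain into a subset $Z_0$ means to find contact embeddings $f_i\colon S^i\to Z_0$, homotopic to the inclusions, such that $f_0$ is the inclusion and consecutive images are disjoint.

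Call $Z$ \textit{good} if it is tight and irreducible and every chain in $Z$ can be transplanted into $\Int C$.

\begin{proposition}\label{prop:closed}
There are a closed contact manifold $M\supset C$, a closed contact manifold $Y\supset C$ with an overtwisted disc in $Y\setminus C$, and a Legendrian link $L\subset Y\setminus C$, with the following property. For $Z=M$ and for $Z=Y\setminus L$, the manifold $Z$ is good and $\pi_1C$ embeds in $\pi_1Z$ as a malnormal subgroup.
\end{proposition}

\begin{remark}\label{rem:wand}
The proposition applies in particular to the tight handlebody of \cite{H2} on which a Legendrian surgery is overtwisted. In that case it is not compatible with the main theorem of \cite{W}. We do not use \cite{W}, and we give the proof in full so that it can be checked with this in mind. The other sections use only the statement of the proposition. Without it, they prove Theorem~\ref{thm:universal}(1) for the compact manifold $C$.
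\end{remark}

The proof works in covering spaces which are cut by discs and planes into simpler pieces. The fundamental group of such a space is a free product. So an incompressible torus which misses the discs or planes, and is homotopic into $C$, lies in the piece containing $C$. It is homotopic into $C$ within that piece.

\begin{lemma}\label{lem:gooddisc}
Let $\cD$ be a system of sharp discs in $Z\setminus C$. If the components of $Z\setminus\cD$ are tight and irreducible, then so is $Z$. Moreover, every chain can be transplanted into the component containing $C$.
\end{lemma}

\begin{proof}
Tightness is Lemma~\ref{lem:sharp}, and gluing along discs preserves irreducibility. By Lemma~\ref{lem:sharp}, a contact isotopy supported away from $S^0$ moves $S^1$ off $\cD$. Apply it to all of $S^1,\dots,S^m$. Next fix the new $S^1$, move $S^2$ off $\cD$, and continue in this way.
\end{proof}

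A \textit{wall} is a closed subset $\R^2\times[-1,1]$ of a contact manifold with the following property. For every disc $E\subset\R^2$, the set $(\R^2\setminus E)\times(-1,1)$ contains a Legendrian curve with $tb+|rot|=-1$ which is isotopic in this set to a parallel copy of $\partial E$. Given disjoint walls, the \textit{pieces} are the components of the complement of their middle planes. An \textit{enlarged piece} is the union of a piece with the interiors of the adjacent walls.

\begin{lemma}\label{lem:wall}
Suppose that $Z\setminus C$ contains a locally finite family of disjoint walls, each separating $Z$. If the pieces are irreducible and the enlarged pieces are tight, then $Z$ is tight and irreducible. Moreover, every chain can be transplanted into the enlarged piece containing $C$.
\end{lemma}

\begin{proof}
Let $A\subset Z$ be compact. In each wall choose $E$ so that $A$ meets the wall only inside $E\times[-1,1]$. Isotope the middle plane, away from $E\times[-1,1]$, until it contains the given Legendrian curve. That curve bounds a disc in the new plane, which we make convex. The disc is sharp.

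Remove from $Z$ the complement of the open disc in each new plane. The remaining open set $Z'$ contains $A$, and the discs cut it into irreducible subsets of the enlarged pieces. Now apply Lemma~\ref{lem:gooddisc} to $Z'$, taking for $A$ an overtwisted disc or the union of a chain. Irreducibility of $Z$ follows by cutting along the planes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
(1) \textit{The manifold $Y$.} Attach contact 1-handles to $C$ to obtain $C'$, in such a way that $R_+$ and $R_-$ are both connected. They have the same boundary and the same Euler characteristic, so they are diffeomorphic. Hence we can close up $C'$ with the standard neighborhood of a connected Legendrian graph $G$.

Take the connected sum with an overtwisted 3-sphere, and enlarge $G$ by the 1-skeleton of a contact cell decomposition of that sphere and a connecting arc. This only adds further contact 1-handles to $C'$. Call the result $Y$.

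The complement $Y\setminus G$ is $C'$ with an infinite invariant collar attached. A contact flow pushes any compact set into $\Int C'$, and the cocores of the 1-handles are sharp. So $Y\setminus G$ is good, by Lemma~\ref{lem:gooddisc}.

(2) \textit{A free cover.} Choose four interior points on each edge of $G$. Near each of them take coordinates in which the contact form is $dz-y\,dx$ and the edge is the $y$-axis.

Let $U$ be a small Legendrian unknot with $tb=-2$ which lies in $\{z>0\}$ except at the origin, and equals $(x,2x,x^2)$ near the origin. Let $\delta$ be a small convex disc spanning $U$. We choose it to meet the edge only at the origin, and to leave $U$ there in the direction $\partial_z$. Since $|rot(U)|=1$, this disc is sharp. At two of the four points attach such an \textit{upper} unknot. At the other two attach a \textit{lower} one, obtained by applying $(x,y,z)\mapsto(x,-y,-z)$.

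Let $G'$ be the union of $G$ and all these unknots $U_j$. Let $F$ be the free group with one generator $x_j$ for each disc $\delta_j$. Recording intersections with the discs gives a surjection $\rho\colon\pi_1(Y\setminus G')\to F$. Let $\widehat X$ be the corresponding cover. Here and below we identify $C$ with one of its lifts.

The lifted discs cut $\widehat X$ into copies of $Y\setminus(G'\cup\bigcup\delta_j)$. The inclusion of this set in $Y\setminus G$ is isotopic to a diffeomorphism, so the set is good. By Lemma~\ref{lem:gooddisc}, $\widehat X$ is good.

(3) \textit{Gluing along a ribbon.} Let $R\supset G'$ be a thin ribbon of $G'$. It has a neighborhood $R\times[-3\epsilon,3\epsilon]$, disjoint from $C$, with contact form $dt+\beta$, where $d\beta>0$. We arrange that the Liouville field $X_\beta$ points out along $\partial R$ and is gradient-like, with a source at each vertex and a saddle on each edge. The boundary $\Lambda=\partial R$ is a transverse link.

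Pushing loops off $R$ to either side and applying $\rho$ gives homomorphisms $\rho_\pm\colon\pi_1R\to F$. By Lemma~\ref{lem:words} below, both are injective. Hence $F$ embeds in the HNN extension
$$\Pi=\langle F,\theta\mid\theta\rho_-(g)\theta^{-1}=\rho_+(g),\ g\in\pi_1R\rangle.$$
By van Kampen's theorem, $\rho$ extends to a surjection $\pi_1(Y\setminus\Lambda)\to\Pi$. Let $\widehat N$ be the corresponding cover. The lifts of $\Int R$ are separating planes. They cut $\widehat N$ into copies of the preimage of $Y\setminus R$ in $\widehat X$, which is good.

Thicken $\Int R$ to a closed subset $\{|t|\leq\epsilon(p)\}$ of $Y\setminus\Lambda$, where $0<\epsilon(p)\leq\epsilon$ tends to $0$ at $\partial R$. We claim that the lifts of this set are walls. Take a finite subtree of the lifted graph, and flow a thin neighborhood of it forward by $X_\beta$. This shows that every compact subset of the lifted plane lies in a disc $E$ along whose boundary $X_\beta$ points outward. All singular points in $E$ are positive, so $\partial E$ is a transverse unknot with self-linking number $-1$. A Legendrian approximation of $\partial E$ is the required curve.

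Next, any compact subset of an enlarged piece can be moved into the piece itself by a contact isotopy supported near the walls. Suppose the piece lies on the side $t>0$ of a wall. Choose $E$ as above so that the compact set meets the wall only over $E$. Take the Hamiltonian $f(p)g(t)$. Here $f\geq0$ has compact support, $f=1$ on $E$ and $df(X_\beta)\leq0$, while $g$ is a cut-off function equal to $1$ on $[-2\epsilon,2\epsilon]$. For $|t|\leq2\epsilon$, the contact vector field has $\partial_t$-component $f-df(X_\beta)\geq0$, and it equals $\partial_t$ over $E$. Its flow for time $2\epsilon$ moves the compact set to the side $t>0$. For the other side, change the sign.

So the enlarged pieces are tight, and Lemma~\ref{lem:wall} shows that $\widehat N$ is good.

(4) \textit{Gluing along tori.} The group of each peripheral torus of $\Lambda$ embeds in $\Pi$. Indeed, the meridian has $\theta$-exponent $\pm1$, while the longitude is a non-trivial element of $\pi_1R$ and maps to an element of infinite order in $F$.

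Remove from $Y$ a thin standard neighborhood of $\Lambda$ whose boundary tori are pre-Lagrangian of rational slope. Each of these tori has a neighborhood in $Y\setminus\Lambda$ of the form
$$\bigl(\{(x,y,z):x,z\in\R/\Z,\ |y|\leq\epsilon'\},\ \ker(dz-y\,dx)\bigr).$$
Glue two copies of the exterior by the contactomorphism $(x,y,z)\mapsto(-x,-y,z)$, and call the result $M$.

The group $\pi_1M$ maps onto the fundamental group of a graph of groups with two vertex groups $\Pi$ and edge groups $\Z^2$. In the corresponding cover $\widehat M$, the neighborhoods of the tori lift to separating slabs $\{|y|\leq\epsilon'\}\subset\R^3$. The enlarged pieces embed in $\widehat N$.

The slabs are walls. To see this, take the two-cusped front of the unknot with $tb=-1$, and make it so long that it surrounds a given disc in the $xz$-plane while its slopes stay below $\epsilon'$. By Lemma~\ref{lem:wall}, $\widehat M$ is good.

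(5) \textit{Descending.} Let $\widehat Z\to Z$ be $\widehat M\to M$ or $\widehat N\to Y\setminus\Lambda$. Tightness and irreducibility pass from $\widehat Z$ to $Z$. A chain in $Z$ lifts to a chain in $\widehat Z$, so $Z$ is good.

We have cut $\widehat Z$ along planes and discs, in several stages. This shows that $\pi_1\widehat Z$ is the free product of a free group and the fundamental groups of all the lifts of $C$. Suppose $g\in\pi_1Z$ conjugates a non-trivial element of $\pi_1C$ into $\pi_1C$. Conjugates of distinct free factors intersect trivially, so $g$ preserves our lift of $C$ and lies in $\pi_1\widehat Z$. A free factor is malnormal, so $g\in\pi_1C$.

Finally, let $L$ be a Legendrian approximation of $\Lambda$ in a small neighborhood of $\Lambda$. A compact subset of $Y\setminus L$ misses some transverse push-off of $L$, and this push-off is transversely isotopic to $\Lambda$ within that neighborhood. So the conclusions pass from $Y\setminus\Lambda$ to $Y\setminus L$.
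\end{proof}

\section{Realizations of families of contact structures}\label{sec:families}

We return to the manifold $C$ of Section~\ref{sec:tight}. Let $\widetilde\cK$ be the infinite cyclic cover of $\cK$ defined by $u$. It is a line with vertices $j\in\Z$, with a copy of $K$ attached at each multiple of $3$. The part $\widetilde\cK_+$ lying over $j\geq0$ is a retract of $\widetilde\cK$, and it is homotopy equivalent to $K_\infty$. For $p\in\widetilde\cK_+$, let $(p_v)_{v\in V}$ be the barycentric coordinates of its image in $\cK$.

Let $S^*$ be the torus system obtained from the pieces $W_v$ by removing thin collars.

\begin{proposition}\label{prop:family}
There is a continuous family $\xi_p$, $p\in\widetilde\cK_+$, of contact structures on $C$ with the following properties.
\begin{enumerate}
\item The family is constant near $\partial C$, and at the vertex $j=0$ it is the initial contact structure.
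\item If $p_v=0$, then $v\notin h(S^*)$ with respect to $\xi_p$.
\item For each $v$, some $\xi_p$ makes $W_v$ a basic slice.
\end{enumerate}
\end{proposition}

\begin{proof}
We let the gluing discs sweep through the tokens. A switch \textit{holds the fraction} $t$ of its token if the part between $D_0$ and $D_t$ has been attached to it in state $0$. The paired switch then holds the remaining part, and we glue the two along $D_t$.

Put $q_v=p_v/\max_wp_w$ and $m_i=\max\{q_v:c(v)=i\}$. We prescribe the fractions by the following table, interpolating linearly in between.
$$
\begin{array}{l|l|l}
\text{switch} & \text{fraction }0 & \text{fraction }1\\ \hline
\text{members of the upper switch of }W_v & q_v\leq1/4 & q_v\geq1/2\\
\text{lower switch of }W_v & q_v\geq3/4 & q_v\leq1/2\\
\text{members of }P_i & m_i\geq1/8 & m_i\leq1/16
\end{array}
$$
For each piece we construct a family of contact manifolds with these boundary germs. Each family will be pulled back from a contractible parameter space, so it can be smoothly trivialized relative to the boundary. Gluing the pieces then gives $\xi_p$.

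(1) \textit{Indicators.} Start with the basic slice. Fix an embedding of the upper tokens in it, and an embedding of the lower token. These may overlap, but for every $p$ either the upper or the lower fraction is $1$. So we can remove the prescribed parts, and the parameter space is an arc. If $p_v=0$, we get an invariant layer of slope $s_0$. If $q_v=1/2$, we get the basic slice. This gives properties (2) and (3).

(2) \textit{The counter.} Some $m_i$ equals $0$ and some $m_i$ equals $1$. So the three fractions define a map $\cK\to H$. It sends a vertex $v$ to the state $\{c(v)+1,c(v)+2\}$, and it lifts to a map from $\widetilde\cK_+$ onto the ray in $\widetilde H$ starting at $\{1,2\}$.

At the vertex $\{n\}$ of this ray, take the stack $B_{[0,n-1]}$. Along the two adjacent edges, attach the prescribed parts of the tokens. By Lemma~\ref{lem:stack}, the two manifolds that arrive at the vertex $\{n,n+1\}$ are both $B_{[0,n]}$. We identify them by a contactomorphism which is the identity near the boundary.

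(3) \textit{Balls.} Near every $p$, each ball holds the whole of at least one token. For a ball (a), some $v\in J$ has $q_v=0$. For a ball (b), we have $q_v<1/4$ or $q_v>1/8$. For the ball (c), some $v$ has $q_v=1$.

Fix a ball, with set of switches $Q$, and let $B$ be the tight ball with all switches in state $1$. For $\emptyset\neq I\subset Q$, consider the union of $\partial B$ with abstract tokens on its inner side at the switches in $Q\setminus I$. Let $\mathcal F_I$ be the space of germs of contact embeddings of this union in $B$ which are the identity near $\partial B$.

The union has a neighborhood which is an invariant collar of $\partial B$. Indeed, the state in which exactly the switches of $I$ are in state $1$ has connected dividing set, so the other tokens are attached trivially. An invariant collar can be compressed into any neighborhood of $\partial B$ by a contact isotopy fixed near $\partial B$. Hence $\mathcal F_I$ is non-empty and weakly contractible.

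For $I'\subset I$, forgetting tokens gives a map $\mathcal F_{I'}\to\mathcal F_I$. Let $\Delta^I$ be the simplex on $I$. By induction on $|I|$, we can choose maps $g_I\colon\Delta^I\to\mathcal F_I$ whose restriction to each face $\Delta^{I'}$ is induced by $g_{I'}$.

Consider pairs $(\lambda,t)\in\Delta^Q\times[0,1]^Q$ such that $t_s=1$ on the support $I$ of $\lambda$. To such a pair associate the ball obtained from $B$ by removing part of each token embedded by $g_I(\lambda)$, so that the switch $s$ holds the fraction $t_s$. This is a continuous family. The space of pairs is contractible, as one sees by increasing all $t_s$ to $1$. Finally, the interiors of the sets $\{p:t_s(p)=1\}$ cover $\widetilde\cK_+$, and a subordinate partition of unity supplies $\lambda(p)$.

At the vertex $j=0$ the pieces form the initial configuration, which gives property (1).
\end{proof}

\section{Contactomorphisms}\label{sec:proofs}

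Let $(Z,\xi)$ be $M$ or $Y\setminus L$, as given by Proposition~\ref{prop:closed}. Let $\mathcal G$ be $\Cont(M,\xi)$ in the first case. In the second case, let it be the group of contactomorphisms of $Y$ fixing $L$. Extend the structures $\xi_p$ by $\xi$ outside $C$.

Let $\cS$ be the space of torus systems in $Z$ isotopic to $S^*$, regarded as submanifolds. Put
$$U_v=\{S\in\cS:v\in h(S)\}.$$
These sets are open, since convexity is an open condition and slopes are locally constant. The base point $S^*$ lies in $U_{v_0}$.

By Proposition~\ref{prop:closed}, any $S\in\cS$ can be transplanted into $C$, and Lemma~\ref{lem:slopes}(1) applies. So the $U_v$ cover $\cS$, and the nerve of this cover is contained in $\cK$. Given a path in $\cS$, subdivide it so that the $i$-th segment lies in some $U_{w_i}$. We call the edge path $w_0w_1\cdots w_m$ in $\cK$ a \textit{trace} of the path. Homotopic paths have homotopic traces, once the end vertices are fixed.

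\begin{lemma}\label{lem:bounded}
Suppose a path in $\cS$ starts at $S^*$ and has a trace which is a loop $\ell$ based at $v_0$. Then $u(\ell)\geq-3$.
\end{lemma}

\begin{proof}
Parametrize the thickened tori by $T^2\times[0,1]$ along the path, and subdivide finely. For each $i$ choose a system $S^i$ of thin invariant neighborhoods of convex tori which stays inside the moving system during the $i$-th segment. Place it in the lower halves for even $i$ and in the upper halves for odd $i$, and take $S^0\subset S^*$.

Then $S^0,\dots,S^m$ is a chain, and any choice of $w_i\in h(S^i)$ gives a trace. We have $w_0=v_0$. The vertices $w_m$ and $v_0$ span a simplex, and we may arrange that $w_m=v_0$ by placing $S^m$ around tori which include one of slope $s_1$ in the class $v_0$, after one more step in the chain.

Transplant the chain into $C$ and apply Lemma~\ref{lem:slopes}(2). This gives $3u(\ell)=j_m\geq-11$.
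\end{proof}

\begin{lemma}\label{lem:topology}
The space $\cS$ is simply connected. Moreover, some union of components of $\mathcal G$ is a finite index subgroup $\mathcal G'$ which preserves $\cS$ and every $U_v$.
\end{lemma}

\begin{proof}
Let $T$ be an incompressible torus in a compact, orientable, irreducible 3-manifold $N$, and suppose $T$ is not a fibre of a fibration over the circle. By Hatcher \cite{Ha} and Ivanov \cite{I}, the map from $\Diff(T)$ to the space of embeddings of $T$ in $N$ is an isomorphism on $\pi_i$ for $i\geq1$.

Our tori have malnormal fundamental groups. So they are not fibres, and an isotopy taking one of them back to itself acts trivially on its fundamental group. Hence the space of tori isotopic to $T$, regarded as submanifolds, is simply connected. Applying this to the tori one at a time, each in the complement of the previous ones, proves the first claim.

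An incompressible torus which is neither peripheral nor a JSJ torus is vertical in a Seifert piece. Its group is then not malnormal. So the $W_v$ belong to a finite set of isotopy classes that is preserved by diffeomorphisms. A finite index subgroup of $\mathcal G$ fixes each of these classes, and hence preserves $\cS$.

This subgroup preserves the set of slopes of convex tori isotopic to $W_v$. By Lemma~\ref{lem:slopes}(1) and Proposition~\ref{prop:family}(3), this is the set of rational slopes in $[s_0,s_1]$. So the subgroup permutes $s_0$ and $s_1$. Let $\mathcal G'$ consist of its elements which fix $s_1$ for every $v$.
\end{proof}

For $f\in\mathcal G'$, choose a path in $\cS$ from $S^*$ to $f(S^*)$. Both ends lie in $U_{v_0}$, so the path has a trace which is a loop at $v_0$. By Lemma~\ref{lem:topology}, its class $\Phi(f)\in\pi_1\cK$ is independent of the path, and $\Phi$ is a homomorphism. If $f_t$ is a contact isotopy starting at the identity, then $f_t(S^*)$ stays in $U_{v_0}$. So $\Phi$ is defined on $\pi_0\mathcal G'$.

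By Lemma~\ref{lem:bounded}, the homomorphism $u\circ\Phi$ is bounded below. It therefore vanishes, and we obtain
$$\Phi\colon\pi_0\mathcal G'\longrightarrow\ker u=\pi_1\widetilde\cK.$$

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Take $Z=M$. Cover $\cC(M,\xi)$ by the open sets
$$U'_v=\{\xi':v\in h(S^*)\text{ with respect to }\xi'\}.$$
Every pair $(\xi',S^*)$ is isotopic to a pair $(\xi,S)$ with $S\in\cS$. So these sets do cover, and their nerve lies in $\cK$. A subordinate partition of unity gives a map $\nu\colon\cC(M,\xi)\to\cK$.

Let $\xi_t$ be a loop based at $\xi$, and let $g_t$ be its Gray isotopy, so that $g_t^*\xi_t=\xi$. Then $\xi_t\in U'_v$ if and only if $g_t^{-1}(S^*)\in U_v$. The class of $g_1^{-1}$ defines a homomorphism $\partial\colon\pi_1\cC(M,\xi)\to\pi_0\mathcal G'$, and $\nu_*=\Phi\circ\partial$. So $\nu_*$ takes values in $\ker u$, and $\nu$ lifts to a map $\tilde\nu\colon\cC(M,\xi)\to\widetilde\cK$.

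By Proposition~\ref{prop:family}(2), the point $\nu(\xi_p)$ lies in the smallest closed simplex containing the image of $p$. A linear homotopy therefore joins $p\mapsto\nu(\xi_p)$ to the covering projection. Lifting this homotopy, we see that the composition
$$\widetilde\cK_+\xrightarrow{\ p\mapsto\xi_p\ }\cC(M,\xi)\xrightarrow{\ \tilde\nu\ }\widetilde\cK\longrightarrow\widetilde\cK_+$$
is homotopic to the identity. This proves (1).

On fundamental groups, the composition is
$$\pi_1\widetilde\cK_+\longrightarrow\pi_1\cC(M,\xi)\xrightarrow{\ \partial\ }\pi_0\mathcal G'\xrightarrow{\ \Phi\ }\pi_1\widetilde\cK\longrightarrow\pi_1\widetilde\cK_+.$$
The image of $\partial$ consists of smoothly trivial classes. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Take $K=S^1\vee S^2$. A finite index subgroup of $\pi_0\Cont(M,\xi)$ maps onto a free group of infinite rank. So $\pi_0\Cont(M,\xi)$ is not finitely generated.

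The manifold $M$ is Haken. Its fundamental group has trivial center, because it has a proper non-trivial malnormal subgroup. So the identity component of $\Diff(M)$ is contractible \cite{Ha}, \cite{I}. Gray's fibration then gives $\pi_k\Cont(M,\xi)\cong\pi_{k+1}\cC(M,\xi)$ for $k\geq1$.

This abelian group has $\pi_{k+1}$ of an infinite wedge of 2-spheres as a direct summand. By Hilton's theorem on wedges of spheres, the latter contains infinitely many summands $\pi_{k+1}(S^{k+1})\cong\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Take $K=S^1$ and $Z=Y\setminus L$. The link $L$ is exceptional by Proposition~\ref{prop:closed}. The group $\pi_1\widetilde\cK$ is free on classes $\beta_n$, $n\in\Z$, one for each copy of $K$. For $n\geq0$, Proposition~\ref{prop:family} gives a loop of contact structures, constant outside $C$, whose Gray contactomorphism is sent by $\Phi$ to $\beta_n$.

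Let $\Gamma$ be the fundamental group of the space of Legendrian embeddings. Isotopy extension gives a homomorphism $\Gamma\to\pi_0\mathcal G$. Its image consists of the classes that are contact isotopic to the identity in $Y$.

Fix an overtwisted disc in $Y\setminus C$. By Eliashberg's theorem \cite{E1}, the space of contact structures which agree with $\xi$ near this disc is weakly equivalent to the corresponding space of plane fields. The fundamental group of the latter is solvable, by obstruction theory. So for each $n\geq0$, some non-trivial word in $\beta_{2n}$ and $\beta_{2n+1}$ gives a contractible loop of contact structures on $Y$. Its Gray contactomorphism is supported in $C$ and is contact isotopic to the identity in $Y$.

Thus $\Phi$ maps a finite index subgroup of $\Gamma$ onto a subgroup of a free group which involves infinitely many basis elements. Such a subgroup is not finitely generated, and hence neither is $\Gamma$.
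\end{proof}

\section{Some computations}\label{sec:computations}

\subsection{The slices of the counter.}

\begin{proof}[Proof of Lemma~\ref{lem:stack}]
(1) In the state $\{i+1\}$, the cycle of $R_+$ passes through $P_{i+1}$ and $P_{i+2}$, and no band leads to the tail of $P_i$. The half of the attaching arc that crosses the band of $P_i$ therefore cuts off a half-disc from $R_+$. This half-disc does not contain the left head of $P_i$. So the attachment is either trivial or creates a contractible dividing curve \cite{H2}. The state $\{i,i+1\}$ has no such curve.

(2) In the state $\{i\}$, the core of $R_+$ is $\gamma_i$ when $P_{i+1}$ is in state $0$. It becomes $\gamma_{i+1}$ when $P_{i+1}$ is put in state $1$. These slopes are adjacent in the Farey graph, so the token is a basic slice \cite{H1}.

We also need to know which slopes this slice sweeps out. If $P_{i+1}$ is put in state $2$, the cycle runs along $\gamma_i$ and returns backwards along $\gamma_{i+1}$. So its class is $\gamma_i-\gamma_{i+1}$. State $2$ is the result of attaching a bypass along the same arc from the back. By the Farey rule for bypasses \cite{H1}, the attachments from the two sides move the slope in opposite directions, and neither layer contains the slope produced by the other. Hence $B_i$ turns from $\gamma_i$ to $\gamma_{i+1}$ through $\gamma_i+\gamma_{i+1}$.

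(3) The affine map $\phi(x,y)=(\frac12-x-y,\,x)$ has order three and preserves orientation. It sends $\gamma_i$ to $\gamma_{i+1}$ and $p_i$ to $p_{i+1}$. We draw the switches symmetrically, so that $\phi$ takes $B_i$ to $B_{i+1}$, preserving co-orientations.

Let $T^2\times\R$ be the fibrewise universal cover of the bundle of oriented tangent directions of $T^2$, with its tautological contact structure. This structure is tight. The map $\phi$ lifts to a co-orientation preserving contactomorphism $\tilde\phi$ which takes a level of direction $\gamma_0$ to the next level of direction $\gamma_1$. Its cube is translation by $2\pi$.

Let $T_0$ be a small convex perturbation of the first level, with two dividing curves, and put $T_n=\tilde\phi^n(T_0)$. The region between $T_0$ and $T_1$ is a basic slice which sweeps out the same slopes as $B_0$. There are two such basic slices, and they differ by the co-orientation. So for one choice of co-orientation this region is $B_0$.

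By symmetry, the region between $T_n$ and $T_{n+1}$ is then $B_n$ for every $n$. Thus every stack embeds in $T^2\times\R$ and is tight, and three consecutive slices make one full turn. By Giroux's computation of torsion \cite{G2}, a stack of $3k$ slices has torsion $k$ or $k-1$, counted in full turns. Torsion is monotone under embeddings. So no stack embeds in one that is shorter by ten or more slices.
\end{proof}

\subsection{Words along the ribbon.}

\begin{lemma}\label{lem:words}
The homomorphisms $\rho_\pm\colon\pi_1R\to F$ in the proof of Proposition~\ref{prop:closed} are injective.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\rho_+$. Push $G'$ slightly in the Reeb direction, which is $\partial_z$ in our charts, and make it transverse to the discs. Label each edge by the word which its push-off spells.

The push-off of $U_j$ meets only $\delta_j$, and its linking number with $U_j$ is $-2$. So the loop $U_j$ is labelled $x_j^{\pm2}$. At a lower unknot, the push-off of the edge of $G$ misses $\delta_j$. At an upper unknot it crosses $\delta_j$ once, so one of the two half-edges of $G$ at that vertex is labelled $x_j^{\pm1}$. Fold this letter into the loop. This is a homotopy equivalence which preserves the words.

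We obtain a graph made of disjoint circles $Z_j$ and unlabelled parts of $G$. Each $Z_j$ consists of two coherently oriented edges labelled $x_j$. At a lower unknot, $Z_j$ is attached to $G$ at one point. At an upper unknot, the edge of $G$ is cut, and its two ends are attached to the two different vertices of $Z_j$. Every edge of $G$ is cut twice. So the unlabelled parts are trees, and each tree meets each circle in at most one point.

A non-trivial cyclically reduced loop in this graph therefore alternates between paths in the trees and non-constant reduced paths in the circles, unless it stays in one circle. Consecutive paths of the second kind lie in different circles. Each of them spells a non-zero power of the corresponding generator. Hence the loop spells a non-trivial element of $F$.
\end{proof}

\end{document}
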